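# Soliton resolution in the sound cone for the intermediate NLS equation on a nonzero background

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the defocusing intermediate nonlinear Schrödinger equation with $|u|^2-\rho^2\in L^2$, $\rho>0$, and $u_x\in H^1$ resolves into dark solitons, in the energy norm, in every subsonic cone. There is exactly one soliton for each eigenvalue of the Lax problem in its spectral gap. The depth is any finite number, and no smallness, weighted decay or genericity is assumed. The same theorem holds for the Gross–Pitaevskii equation. The main tool is a monotonicity formula valid for large solutions.

## 1. Introduction

### 1.1. Setting

Fix $0<\delta<\infty$ and put $D=-i\partial_x$, $K=D\coth(\delta D)$. Pelinovsky's intermediate NLS equation [19] is
$$iu_t-u_{xx}=u\,(i\partial_x-K)(|u|^2-\rho^2).\tag{INLS}$$
Rescaling, which changes $\delta$, we take $\rho=1$. Let $\mathcal Z$ be the set of functions with
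$$\|u\|_{\mathcal Z}:=\|u\|_\infty+\|u'\|_{H^1}+\||u|^2-1\|_2<\infty .$$
We use the following result of Akahori, Badreddine, Ibrahim and Kishimoto [2, Theorem 1.3]: *each $u_0\in\mathcal Z$ generates a unique solution $u\in C(\mathbb R;\mathcal Z)$, and $\sup_t\|u(t)\|_{\mathcal Z}<\infty$.*

By the local conservation of mass there is a function $\Theta$ with $\Theta_x=\frac12(|u|^2-1)$ and $\Theta_t=\operatorname{Im}\bar uu_x+\frac12(|u|^4-1)$. The function $v(t,x+t)=\overline{u(t,x)}e^{-i\Theta(t,x)}$ solves
$$iv_t+v_{xx}=Vv,\qquad V=K\eta+\tfrac14(n^2-1),\qquad n=|v|^2,\quad \eta=n-1.\tag{1.1}$$
The conserved energy is $E=\int|v'|^2+\frac12\eta K\eta+\frac14\eta^2+\frac1{12}\eta^3$, and the sound speed is $c_s=\sqrt{1+2/\delta}$.

For $|c|<c_s$ there is a unique $\kappa\in(0,\frac\pi{2\delta})$ with
$$c^2=1+4\kappa\cot(2\delta\kappa)-4\kappa^2.\tag{1.2}$$
The dark solitons of (1.1) and (INLS) are $S_c(x-ct)$ and $Q_c(x-(c-1)t)$, where
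$$\Gamma(x)=\arg(1+e^{2\kappa(x+i\delta)}),\qquad S_c=\cos\Gamma-(2\kappa+ic)\sin\Gamma,\qquad Q_c=\overline{S_c}\,e^{i\Gamma}.$$
They satisfy $|S_c|^2=|Q_c|^2=1-2\Gamma'$.

For $W$ holomorphic in $|\operatorname{Im}z|<\delta$, write $W_\pm(x)=W(x\pm i\delta)$. In our gauge, the Lax problem of Pelinovsky and Grimshaw [20] is
$$W_--W_+=\bar vf,\qquad Df+\tfrac12v(W_-+W_+)=\lambda f.\tag{1.3}$$
Its spectral gap is parametrized by
$$\lambda=\lambda(c)=\frac c2+\frac1{4\delta}\log\frac{(c+1)^2+4\kappa^2}{(c-1)^2+4\kappa^2},\qquad |c|<c_s .$$
Let $\sigma(v)$ be the set of $c\in(-c_s,c_s)$ for which (1.3) has a nonzero solution decaying exponentially at both ends. We write $\sigma(u_0)$ and $E(u_0)$ for $\sigma(v(0))$ and $E(v(0))$.

### 1.2. Results

**Theorem 1.** *Let $u_0\in\mathcal Z$. The set $\sigma=\sigma(u_0)$ has no accumulation point in $(-c_s,c_s)$, and the following hold as $t\to+\infty$.*

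*(a) For each $c\in\sigma$ there are real functions $x_c,\theta_c$ such that $x_c(t)=(c-1)t+O(\sqrt t)$, $\dot x_c(t)\to c-1$, and*
$$e^{-i\theta_c(t)}u(t,x_c(t)+\cdot)\to Q_c\quad\text{in }H^1_{\rm loc}.$$

*(b) Let $0<c_0<c_s$ with $\pm c_0\notin\sigma$, and let $I_t=\{|x+t|\le c_0t\}$. With sums over $c\in\sigma\cap(-c_0,c_0)$,*
$$\Big\|u_x-\sum e^{i\theta_c}Q_c'(\cdot-x_c)\Big\|_{L^2(I_t)}+\Big\||u|^2-1-\sum(|Q_c|^2-1)(\cdot-x_c)\Big\|_{L^2(I_t)}\to0 .$$

*The analogous statement, with the same $\sigma$, holds as $t\to-\infty$.*

**Corollary 2.** *(i) Every $u_0\in\mathcal Z$ satisfies the sharp inequality $\sum_{c\in\sigma(u_0)}E(Q_c)\le E(u_0)$.*

*(ii) Suppose that $\sigma(u_0^*)$ is finite and that equality holds for $u_0^*$. Let $u_0\in\mathcal Z$ tend to $u_0^*$ in the distance*
$$\|u_0-u_0^*\|_\infty+\|(u_0-u_0^*)'\|_2+\||u_0|^2-|u_0^*|^2\|_2 .$$
*Then each point of $\sigma(u_0^*)$ is a limit of points of $\sigma(u_0)$. If the sums in (b) are taken over these points and the norms over all of $\mathbb R$, the $\limsup_{t\to\infty}$ of the resulting expression tends to zero.*

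By Theorem 1, the hypothesis of (ii) holds for solitons. It also holds for multi-solitons, meaning solutions that split in the energy norm into solitons of distinct speeds.

**Theorem 3.** *Theorem 1 also holds for solutions $v\in C(\mathbb R;\mathcal Z)$ of the Gross–Pitaevskii equation $iv_t+v_{xx}=2(|v|^2-1)v$. Here $c_s=2$, the speeds are $c$ rather than $c-1$, and $I_t=\{|x|\le c_0t\}$. The profiles are $\kappa\tanh(\kappa x)+ic/2$ with $\kappa=\sqrt{1-c^2/4}$, and $\sigma$ is defined by the Zakharov–Shabat problem (8.1).*

We do not describe the radiation in the sonic and supersonic regions, and we do not treat $\delta=\infty$.

### 1.3. Previous work

For (INLS) on a nonzero background, the known results are the explicit multi-solitons and their asymptotics [19, 16, 1], a formal inverse scattering theory [20], and global well-posedness [2]. To my knowledge there was no rigorous large-time description of non-explicit solutions, even near one soliton.

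On a zero background, local well-posedness holds in $H^s$ for $s>0$ [4], and small $L^2$ data scatter [10]. At infinite depth, see [5, 21] for nonzero backgrounds and [13, 22] for soliton resolution in the focusing case with zero background. Soliton resolution for Benjamin–Ono [7] rests on an explicit solution formula, which has no known analogue at finite depth.

For Gross–Pitaevskii, resolution in subsonic cones was known for data converging to the background in weighted spaces, with rates that we do not obtain [23, 6]. Without weights, asymptotic stability was known for small perturbations of solitons [3, 9, 11]. Theorem 3 needs neither weights nor smallness.

### 1.4. Method

The solution of (1.3) that decays at $-\infty$ never vanishes on the real line. Its logarithmic derivative gives a complex conservation law (Section 4). Near the two edges of the gap, these laws combine into a monotonicity formula. The only term without a sign is a winding number, which vanishes when there are no eigenvalues in between (Section 5). Darboux transformations then remove and restore the solitons one at a time (Section 6).

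Several ideas are borrowed:

- Darboux transformations for (INLS) appear in [20]; we use the double commutation form, as in [8].
- Reduction to a soliton-free problem follows [17, 18].
- Momentum monotonicity near solitons comes from [15, 3].
- Conserved quantities built from the Lax problem are used as in [12, 14].

The main new ingredients are Proposition 5.1 and Theorem 5.2.

## 2. Notation

Primes denote derivatives in $x$ or $z$. Put $W^*(z)=\overline{W(\bar z)}$, $\mu=\frac\pi{2\delta}$, $j=\operatorname{Im}\bar vv'$ and $\mathfrak e=|v'|^2+\eta^2$.

**Constants.** For $|c|<c_s$ set
$$q=c+2i\kappa,\quad A_0=\tfrac{q+1}2,\quad B_0=\tfrac{q-1}2,\quad k_0=2\kappa\cot2\delta\kappa,\quad m_0=\frac\kappa{\sin2\delta\kappa}.$$
Relation (1.2) says that
$$2B_0\bar A_0=k_0+2i\kappa=2m_0e^{2i\delta\kappa}.\tag{2.1}$$
Hence there is a unique $\zeta$ with $\operatorname{Im}\zeta=-\kappa$ and $e^{2\delta\zeta}=A_0/B_0$. With $\Lambda(\xi)=\xi+\frac12\coth\delta\xi$, we have
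$$\coth\delta\zeta=q,\qquad A_0=\frac{e^{\delta\zeta}}{2\sinh\delta\zeta},\qquad B_0=\frac{e^{-\delta\zeta}}{2\sinh\delta\zeta},\qquad m_0=|2\sinh\delta\zeta|^{-2},$$
$$\Lambda(\zeta)=\lambda,\qquad \ell:=\Lambda'(\zeta)=\tfrac\delta2(c_s^2-q^2)=1-2\delta A_0B_0\ne0 .$$
Since $d\lambda/dc=\ell\,d\zeta/dc\neq0$, the map $c\mapsto\lambda$ is a diffeomorphism onto $\{|\lambda|<\min_{\xi>0}\Lambda(\xi)\}$.

The only roots of $\Lambda=\lambda$ in $|\operatorname{Im}\xi|<2\mu$ are $\zeta$ and $\bar\zeta$. Indeed, there is no real root. A root with $\operatorname{Im}\xi=-\kappa_1<0$ has $\coth\delta\xi=c_1+2i\kappa_1$ for some real $c_1$. This forces $\sin2\delta\kappa_1>0$ and (2.1) for $(c_1,\kappa_1)$. So $\xi=\zeta(c_1)$ and $c_1=c$.

**Symmetry.** If $(f,W)$ solves (1.3) for $(v,c)$, then $(\bar f,-W^*)$ solves it for $(\bar v,-c)$. Under $c\mapsto-c$, the constants $q,\zeta,\ell$ become $-\bar q,-\bar\zeta,\bar\ell$.

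**Spaces.** For $\alpha\le\beta$ let $H^k_{\alpha,\beta}=(e^{\alpha x}+e^{\beta x})H^k$. A multiplier that is bounded and holomorphic near $\{\alpha\le-\operatorname{Im}\xi\le\beta\}$ acts boundedly on this space. Let $\mathcal O_{\alpha,\beta}$ consist of the holomorphic $W$ for which $W(\cdot+iy)$, $|y|<\delta$, is bounded in $H^0_{\alpha,\beta}$. If $0<\alpha\le\beta<2\mu$ and $h\in H^0_{\alpha,\beta}$, the unique $W\in\mathcal O_{\alpha,\beta}$ with $W_--W_+=h$ is
$$W(\cdot+iy)=\frac{e^{-yD}}{2\sinh\delta D}\,h.\tag{2.2}$$

**Kernels.** The probability density $P(x)=\frac\mu2\operatorname{sech}^2\mu x$ has symbol $\delta\xi/\sinh\delta\xi$. Also
$$Kg(x)=\frac{g(x)}\delta-\mathrm{p.v.}\!\int\mathcal K(y)\,(g(x+y)-g(x))\,dy,\qquad \mathcal K(y)=\frac{\mu}{2\delta\sinh^2\mu y}\ge\frac{P(y)}\delta.\tag{2.3}$$

## 3. Weyl solutions

In this section $v\in\mathcal Z$ is fixed. A *Weyl solution* is a nonzero solution $(f,W)\in H^1_{\alpha,\beta}\times\mathcal O_{\alpha,\beta}$ of (1.3), for some $0<\alpha<\kappa<\beta<\mu$. Write
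$$w=W|_{\mathbb R},\qquad h=W_--W_+,\qquad g=W_-+W_+,\qquad N=|f|^2 .$$

**Lemma 3.1.** *For each $|c|<c_s$ there is a Weyl solution, unique up to a scalar. It satisfies*
$$|w|^2=\frac1{2\delta}P*N>0,\qquad 2W_+\overline{W_-}=KN+iN'.\tag{3.1}$$

*Proof.* By (2.2), the problem is $\mathcal Lf=\lambda f$, where
$$\mathcal L=D+\tfrac12v\coth(\delta D)\bar v:H^1_{\alpha,\beta}\to H^0_{\alpha,\beta}.$$
Choose a $C^1$ function $\theta$ equal to $\arg v$ for large $|x|$. Then $\theta'\to0$ and $e^{-i\theta}v\to1$ at infinity, so $e^{-i\theta}\mathcal Le^{i\theta}-\Lambda(D)$ is compact. The operator $\Lambda(D)-\lambda$ is $D-\zeta$ times an invertible multiplier, and $D-\zeta$ is onto with kernel $\mathbb Ce^{i\zeta x}$. Thus $\mathcal L-\lambda$ has index one, and a Weyl solution exists.

For any Weyl solution, bootstrapping gives $f\in H^3_{\alpha,\beta}$, with $W(\cdot+iy)$ bounded in $H^2_{\alpha,\beta}$. So $G=WW^*\in\mathcal O_{2\alpha,2\beta}$. By (1.3), $N'=2\operatorname{Im}G_+$, that is, $G_--G_+=DN$. Formula (2.2) at $y=0$ and $y=\delta$ gives (3.1). In particular the functional $w(0)$ is injective on the space of solutions, which proves uniqueness. ∎

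It follows that $f\mapsto((\mathcal L-\lambda)f,w(0))$ is an isomorphism. So the solution with $w(0)=1$ depends continuously on $c$. It is also locally Lipschitz in $v$, for the distance $\|v_1-v_2\|_2$ on bounded subsets of $\mathcal Z$.

Define
$$Z=\frac{w'}w-i\zeta=r+is,\qquad Y=\frac{f}{2\sinh(\delta\zeta)\,w},\qquad A=\frac{W_-}f,\qquad B=\frac{W_+}f,$$
with $r,s$ real. Let $c$ range over a compact set $\mathcal C\subset(-c_s,c_s)$, put $\nu=\min_{\mathcal C}\kappa$, and define the envelope
$$\epsilon(x)^2=\int e^{-\nu|x-y|}\mathfrak e(y)\,dy .$$
Then $\|\epsilon\|_2\lesssim1$, $|\eta|\lesssim\epsilon$, and $\epsilon(y)\le e^{\nu|x-y|/2}\epsilon(x)$.

**Lemma 3.2.** *With constants depending only on $\delta$, $\mathcal C$ and $\|v\|_{\mathcal Z}$, the following hold.*

*(a) The functions $Z,Y,1/Y,A,B$ are bounded, and their derivatives are bounded in $H^1$.*

*(b) $Z'+Z(Z+2\kappa)=R$, where $|R|\lesssim\epsilon$.*

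*(c) $f/w=vh/w+O(\epsilon)$. For $|y|\le\delta$ and $C_y=(e^{-y\zeta}-e^{-y\bar\zeta})/2\kappa$,*
$$W(x+iy)/w(x)=e^{-y\zeta}+C_yZ(x)+O(\epsilon(x)).$$

*(d) $\|Z(Z+2\kappa)\|_2\lesssim1$ and $Z(-\infty)=0$. If $c\notin\sigma(v)$, then $Z\in L^2$, $Z(+\infty)=0$ and $w\notin L^2$. If $c\in\sigma(v)$, then $Z(+\infty)=-2\kappa$.*

*Proof.* *Local bounds.* Since $|P'|\le2\mu P$, (3.1) gives the Harnack inequality
$$|w(y)|\le e^{\mu|x-y|}|w(x)|.\tag{3.2}$$
Put $\|\phi\|_{k,x}=\|\operatorname{sech}(\frac32\mu(\cdot-x))\phi\|_{H^k}/|w(x)|$. By (3.1) and (3.2), $\|f\|_{0,x}+\|w\|_{0,x}\lesssim1$. We have
$$Dw=\frac1{2\delta}P*h,\qquad W(\cdot+iy)-w=\frac{e^{-yD}-1}{2\sinh\delta D}h,$$
and these multipliers are bounded and holomorphic for $|\operatorname{Im}\xi|\le\frac32\mu$. Bootstrapping in (1.3) yields
$$\|f\|_{3,x}+\|w\|_{4,x}+\|W(\cdot+iy)\|_{2,x}\lesssim1.\tag{3.3}$$

*Lower bound for $f$.* By (3.1), $KN=\frac12(|g|^2-|h|^2)\ge-\frac12nN$. Split the integral in (2.3) at $|y|=y_0<1$. On the inner part use $|N''|\lesssim|w(x)|^2$, and on the outer part use $\mathcal K\ge P/\delta$ and (3.1). This gives
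$$(2-Cy_0)|w(x)|^2\le Cy_0^{-1}N(x).$$
Hence $|f|\sim|w|$, and the functions in (a) are bounded.

*Parts (b) and (c).* Let $\Delta(\xi)=2\sinh(\delta\xi)(\Lambda(\xi)-\lambda)$. By (1.3),
$$\Delta(D)w=(D-\lambda)h+\tfrac12g=-i\bar v'f-\tfrac12\eta g=:\mathcal E .$$
By (3.2) and (3.3), $\|\mathcal E\|_{0,x}\lesssim\epsilon(x)$ and $\int\|\mathcal E\|_{1,x}^2\,dx\lesssim1$. The multipliers
$$M=\frac{(\xi-\zeta)(\xi-\bar\zeta)}{\Delta(\xi)},\qquad M_y=\frac{e^{-y\xi}-e^{-y\zeta}-iC_y(\xi-\zeta)}{\Delta(\xi)}$$
are holomorphic for $|\operatorname{Im}\xi|\le\frac32\mu$. There $M$ decays exponentially and $M_y=O(\langle\xi\rangle^{-1})$. We have
$$R=-M(D)\mathcal E/w,\tag{3.4}$$
and the remainder in the expansion of $W/w$ is $M_y(D)\mathcal E/w$. Both functions are therefore $O(\epsilon)$ and bounded in $H^2(\mathbb R)$. Finally, $f=vh-\eta f$.

*Part (d).* Put $T=Z(Z+2\kappa)$ and $\Phi=|Z|^2/(|Z|^2+|Z+2\kappa|^2)\in[0,1]$. Then
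$$\Phi'=\frac{4\kappa(\operatorname{Re}\bar TR-|T|^2)}{(|Z|^2+|Z+2\kappa|^2)^2}\le-C^{-1}|T|^2+C|R|^2.\tag{3.5}$$
So $\|T\|_2\lesssim1$. Since $Z$ is Lipschitz, at each end it tends to $0$ or $-2\kappa$, with square integrable difference. Now (d) follows from $(\log|w|)'=\kappa+r$ and (3.3).

*Derivatives in (a).* By (b) and (d), $Z'$ is bounded in $H^1$. By the $H^2$ bound on the remainder in (c), so is $(W_\pm/w)'$. The same holds for $(f/w)'$, because $f/w=vh/w-\eta f/w$, with $\eta$ bounded in $H^2$ and $f/w$ bounded in $W^{2,\infty}$. ∎

**Lemma 3.3.** *The set $\sigma(v)$ has no accumulation point in $(-c_s,c_s)$. If $\mathcal C\cap\sigma(v)=\emptyset$, then $\sup_{c\in\mathcal C}\|Z\|_2<\infty$.*

*Proof.* For decaying solutions, $g=2\cosh(\delta D)w$ and $h=2\sinh(\delta D)w$ in $L^2$. Two of them therefore satisfy
$$2(\lambda_1-\lambda_2)\langle f_1,f_2\rangle=\langle g_1,h_2\rangle-\langle h_1,g_2\rangle=0 .$$
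So $\sigma(v)$ is countable. Near a given $c$, fix $0<\alpha<\kappa$. Then $\mathcal L-\lambda:H^1_{\alpha,\alpha}\to H^0_{\alpha,\alpha}$ is an analytic Fredholm family of index zero. By Lemma 3.2(d), for real $\lambda$ it has a kernel exactly when $c\in\sigma(v)$. The analytic Fredholm theorem gives the first claim.

Let $c_1\notin\sigma(v)$. Choose $x_1$ so large that $\Phi(x_1)$ is small at $c=c_1$ and $\int_{|x|>x_1}\epsilon^2$ is small. By continuity in $c$ and (3.5), $\Phi\le\frac12$ on $|x|\ge x_1$ for all $c$ near $c_1$. There $|Z|\le|T|/\kappa$. The second claim follows by compactness. ∎

## 4. Conservation laws

Call a continuous solution $v$ of (1.1) on $\mathbb R^2$ *admissible* if $\sup_t\|v(t)\|_{\mathcal Z}<\infty$. Then $v_t\in L^\infty_tL^2_x$. From now on, implicit constants may depend on $v$ and $\mathcal C$, but not on $t$.

### 4.1. Evolution of the Weyl solution

Put $F=e^{-i\lambda x}f$, $\Psi=e^{-i\lambda z}W$, $a=e^{\lambda\delta}\Psi_-$ and $b=e^{-\lambda\delta}\Psi_+$. Then $A=a/F$, $B=b/F$, and (1.3) becomes
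$$a-b=\bar vF,\qquad F'=-\tfrac i2v(a+b).\tag{4.1}$$
Let $U$ be the bounded holomorphic function with $U(\cdot+iy)=\frac{De^{-yD}}{\sinh\delta D}\eta$. Thus $U_\pm=K\eta\pm i\eta'$ and $U|_{\mathbb R}=P*\eta/\delta$. Define
$$\dot\Psi=-i(\Psi''-U\Psi),\qquad \dot F=\tfrac12\big(v'(a+b)-v(a+b)'\big)-\tfrac i4(n^2-1)F,$$
and let $\dot a,\dot b$ be formed from $\dot\Psi$ as $a,b$ are from $\Psi$. Using only (4.1), one computes
$$\dot a-\dot b-\bar v\dot F=-i(\bar v''-V\bar v)F,\qquad \dot F'+\tfrac i2v(\dot a+\dot b)=\tfrac12(v''-Vv)(a+b).\tag{4.2}$$

**Lemma 4.1.** *For admissible $v$, the Weyl solution can be normalized so that $F_t=\dot F$ and $\Psi_t=\dot\Psi$. Then $\|w(t)\|_2\in(0,\infty]$ is constant. In particular $\sigma(v(t))$ is independent of $t$.*

*Proof.* Start with the normalization $w(t,0)=1$. The solution is locally Lipschitz in $t$, so we may differentiate (4.1) for almost every $t$. By (4.2) and (1.1), the pair $(F_t-\dot F,\Psi_t-\dot\Psi)$ solves (4.1) in the same weighted spaces. By uniqueness it equals $-\dot\Psi(t,0)\,(F,\Psi)$. A time-dependent scalar factor removes this term.

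On the real axis we then have $\partial_t|w|^2=\partial_x(2\operatorname{Im}\bar\Psi\Psi')$, and the flux is bounded by $C|w|^2$. Hence
$$\int_{|x|<L}|w(t)|^2\le\int_{|x|<L+C|t-t'|}|w(t')|^2$$
for all $t,t'$. Let $L\to\infty$ and use Lemma 3.2(d). ∎

We keep this normalization and write $\sigma(v)$ for the common spectrum. Since $\Psi'/\Psi=Z-\frac i2q$ on $\mathbb R$,
$$\partial_t\log\Psi=\tfrac i4q^2-qZ-iZ^2-iZ'+iU.\tag{4.3}$$

### 4.2. A complex conserved density

Write $g_1\equiv g_2$ if $g_1-g_2$ is the $x$-derivative of an element of $L^\infty_t(L^1_x+L^2_x)$. We use three elementary facts.

- If $g\in L_t^\infty L^2_x$ and $(m(\xi)-m(0))/\xi$ is bounded, then $m(D)g\equiv m(0)g$.
- If $g\in L^\infty_tL^1_x$ and $k$ decays exponentially, then $k*g\equiv(\int k)g$.
- If $g\equiv0$ and $\chi\in C_c^\infty$, then $t^{-1}\int\chi(x/t)g\,dx=O(t^{-3/2})$ for $t\ge1$.

The mass and momentum laws for (1.1) are
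$$\eta_t+2j'=0,\qquad j_t+(2|v'|^2-\tfrac12\eta'')'+nV'=0 .$$
Let $\mathsf H$ be the harmonic function in $0<y<\delta$ with values $0$ at $y=0$ and $\eta$ at $y=\delta$. Then $K\eta=\mathsf H_y|_{y=\delta}$, and
$$\eta'K\eta=\tfrac12\partial_x\int_0^\delta(\mathsf H_y^2-\mathsf H_x^2)\,dy,\qquad \eta K\eta\equiv\int_0^\delta|\nabla\mathsf H|^2dy .$$
Also $nV'=(K\eta+\eta K\eta+\frac16n^3)'-\eta'K\eta$. So the density $2j$ has a flux $\equiv c_s^2\eta+\mathfrak p$, where
$$\mathfrak p=4|v'|^2+\eta^2+\tfrac13\eta^3+\int_0^\delta(\mathsf H_y^2+3\mathsf H_x^2)\,dy .$$
The energy density $\mathfrak h=|v'|^2+\frac14\eta^2+\frac1{12}\eta^3+\frac12\int_0^\delta|\nabla\mathsf H|^2dy$ satisfies
$$\mathfrak p\ge2\mathfrak h\ge\tfrac13\mathfrak e,\qquad \mathfrak h_t=\partial_x\Big(2\operatorname{Re}\bar v'v_t+\int_0^\delta\mathsf H_x\mathsf H_t\,dy\Big).\tag{4.4}$$
This last flux lies in $L^\infty_tL^1_x$.

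Now define
$$\mathfrak m=2j+q\eta-2i\ell Z .$$
Combine the mass and momentum laws with the $x$-derivative of (4.3). Since $U\equiv\eta/\delta$ and $c_s^2-2\ell/\delta=q^2$, we obtain
$$\mathfrak m_t+\mathfrak f'=0,\qquad \mathfrak f\equiv q\,\mathfrak m+\mathfrak p+2\ell Z^2+2\ell Z'.\tag{4.5}$$
The next lemma shows that $\mathfrak m$ is quadratic up to a derivative. This is why no weighted decay is needed.

**Lemma 4.2.** *If $c\notin\sigma(v)$, then at each time*
$$\mathfrak m=\frac{i\ell}\kappa Z^2+\mathfrak m_1+\mathfrak m_2',\qquad \|\mathfrak m_1\|_1+\|\mathfrak m_2\|_2\lesssim1+\|Z\|_2 .$$

*Proof.* Write $\approx$ for equality up to terms $\mathfrak m_1+\mathfrak m_2'$ obeying this bound. The kernel of $M(D)$ is $O(e^{-3\mu|x|/2})$. By (3.2),
$$\Big|\frac{w(y)}{w(x)}-e^{i\zeta(y-x)}\Big|\le e^{\mu|x-y|}\Big|\int_x^yZ\Big| .$$
Since $\|\mathcal E/w\|_2\lesssim1$, formula (3.4) and Cauchy–Schwarz give
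$$R\approx-M(D+\zeta)(\mathcal E/w)\approx-M(\zeta)\,\mathcal E/w .$$
By Lemma 3.2(c),
$$\mathcal E/w=-\sinh(\delta\zeta)(2j+q\eta+i\eta')+O\big(\mathfrak e^{1/2}(|Z|+\epsilon)\big).$$
Also $M(\zeta)\sinh\delta\zeta=-i\kappa/\ell$. Thus $Z^2+2\kappa Z\approx R\approx-\frac{i\kappa}\ell(2j+q\eta)$, which is the claim. ∎

**Proposition 4.3.** *If $\mathcal C\cap\sigma(v)=\emptyset$, then uniformly in $t$, $x$ and $c\in\mathcal C$,*
$$|Z|+|Y-v|+|A-A_0\bar v|+|B-B_0\bar v|\lesssim\epsilon .$$

*Proof.* Test (4.5) against a cutoff $\chi(x/L)$ on a finite time interval and let $L\to\infty$. The terms of the flux involving $Z$ are uniformly bounded and tend to zero as $|x|\to\infty$ at each time. The other terms lie in $L^\infty_t(L^1+L^2)$ or are $\equiv0$. By dominated convergence, $\int(\frac{i\ell}\kappa Z^2+\mathfrak m_1)$ is conserved.

Applying Lemma 3.3 at $t=0$, we get $|\int Z^2|\lesssim1+\|Z\|_2$. Moreover $|s|\le|Z(Z+2\kappa)|/\kappa$, so $\|s\|_2\lesssim1$. Since $|Z|^2=\operatorname{Re}Z^2+2s^2$, it follows that $\|Z\|_2\lesssim1$.

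Therefore $|\int_y^xZ|\le\kappa(x-y)+C$ for $y<x$. Lemma 3.2(b) now gives
$$|Z(x)|=\Big|\int_{-\infty}^xe^{-2\kappa(x-y)-\int_y^xZ}R(y)\,dy\Big|\lesssim\epsilon(x).$$
The other bounds follow from Lemma 3.2(a) and (c). ∎

## 5. The monotonicity formula

Let $\vartheta$ be a continuous argument of $Y$, and put $X=B_0A-A_0B$. Let $P_{\pm\kappa}(x)=P(x)e^{\mp2\kappa x}/(2\delta m_0)$. These are exponentially decaying probability densities.

**Proposition 5.1.** *Let $v$ be admissible and $c\notin\sigma(v)$. There are functions $d_1,d_2\ge0$ such that*
$$\mathfrak m\equiv2(j-\vartheta')+\frac2{\bar A_0}|X|^2+\frac{A_0}{\bar A_0}\,d_1+2A_0B_0\,d_2.\tag{5.1}$$
*Moreover $|Z|^2\le P_{-\kappa}*|X|^2\equiv|X|^2$.*

*Proof.* Write $N=e^{2\kappa x+\phi}$ and $|w|^2=m_0e^{2\kappa x+\psi}$. Then $\psi'=2r$ and $\phi-\psi=\log|Y|^2=O(\epsilon)$, so $\phi'\equiv2r$. Set
$$\mathsf a=|A|^2-|A_0|^2,\qquad \mathsf b=|B|^2-|B_0|^2,\qquad \mathsf k=KN/N-k_0 .$$
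By (3.1), $2B\bar A=k_0+\mathsf k+i(2\kappa+\phi')$. So $\mathsf a,\mathsf b,\mathsf k,\phi'$ and $X$ are $O(\epsilon)$, by Proposition 4.3.

For nonvanishing $F$, the system (4.1) is equivalent to
$$\bar v=A-B,\qquad F'/F=\operatorname{Im}(B\bar A)-\tfrac i2(|A|^2-|B|^2).\tag{5.2}$$
From this and (2.1) we read off
$$\eta=\mathsf a+\mathsf b-\mathsf k,\qquad 2\vartheta'=\mathsf b-\mathsf a-2s,\qquad |X|^2=|B_0|^2\mathsf a+|A_0|^2\mathsf b-\tfrac12k_0\mathsf k-\kappa\phi'.\tag{5.3}$$

We next prove two inequalities. They involve the constants
$$k_1=\frac{dk_0}{d\kappa}=\frac{k_0-\delta(k_0^2+4\kappa^2)}\kappa,\qquad m_1=\frac{d\log m_0}{d\kappa}=\frac{1-\delta k_0}\kappa .$$

*Convexity.* By (2.3) and $e^\tau\ge1+\tau$,
$$\mathsf k\le-\mathrm{p.v.}\!\int\mathcal K(y)e^{2\kappa y}(\phi(x+y)-\phi(x))\,dy=m(D)\phi',$$
where $m(\xi)=\big((\xi-2i\kappa)\coth\delta(\xi-2i\kappa)-k_0\big)/(i\xi)$. This multiplier is smooth and bounded, with $m(0)=k_1/2$. Hence
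$$\mathsf k\equiv k_1r-d_1,\qquad d_1\ge0.\tag{5.4}$$

*Subharmonicity.* The function $\log(|We^{-i\zeta z}|^2/m_0)$ is subharmonic in $-\delta<y<0$ and is at most $C(1+|x|)$. On $y=0$ it equals $\psi$ and has $y$-derivative $-2s$. On $y=-\delta$ it equals $\phi+\log|A/A_0|^2$, which is at most $\phi+\mathsf a/|A_0|^2$.

By the Phragmén–Lindelöf principle it lies below the Poisson integral of $\psi$ and $\phi+\mathsf a/|A_0|^2$. Comparing normal derivatives on $y=0$ gives
$$2\delta s\le P*(\phi+\mathsf a/|A_0|^2)-\delta K\psi .$$
By (3.1), $e^\psi=P_\kappa*e^\phi$, so $\psi\ge P_\kappa*\phi$ by Jensen's inequality. Therefore
$$2\delta s\le P*\mathsf a/|A_0|^2+(P-P_\kappa)*\phi-(\delta K-1)\psi .$$
The last term is $\equiv0$, because the symbol of $\delta K-1$ vanishes to second order at $0$. Also $(P-P_\kappa)*\phi\equiv(\int xP_\kappa)\,\phi'=-\frac12m_1\phi'$. Hence
$$2\delta s\equiv\mathsf a/|A_0|^2-m_1r-d_2,\qquad d_2\ge0.\tag{5.5}$$

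*The identity.* The first two formulas in (5.3) give
$$\mathfrak m-2(j-\vartheta')=2B_0\mathsf a+2A_0\mathsf b-q\mathsf k-4\delta A_0B_0s-2i\ell r .$$
Insert (5.5), then the third formula in (5.3). Using $A_0-B_0=1$ and $k_0-q\bar A_0=-A_0$, we obtain
$$\mathfrak m-2(j-\vartheta')\equiv\frac2{\bar A_0}|X|^2-\frac{A_0}{\bar A_0}\mathsf k+2A_0B_0d_2+\frac{4\kappa+\bar A_0(2A_0B_0m_1-2i\ell)}{\bar A_0}\,r .$$
By (2.1), $\kappa$ times the last numerator equals
$$4\kappa^2-2i\kappa\bar A_0+A_0(k_0+2i\kappa)\big(1-\delta(k_0-2i\kappa)\big)=\kappa A_0k_1,$$
where we used $A_0-\bar A_0=2i\kappa$. Now (5.4) gives (5.1).

*The bound for $Z$.* We have $\sinh(\delta\zeta)Xf=\sinh(\delta(D-\zeta))w$. Thus
$$-iZw=(D-\zeta)w=\frac{\sinh\delta\zeta}\delta\,(Pe^{i\zeta\cdot})*(Xf).$$
Cauchy–Schwarz and (3.1) give $|Z|^2\le P_{-\kappa}*|X|^2$. ∎

**Theorem 5.2.** *For each $0<c_0<c_s$ there is $c_*\in(c_0,c_s)$, depending only on $c_0$ and $\delta$, with the following property. If $v$ is admissible and $\sigma(v)\cap[-c_*,c_*]=\emptyset$, then*
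$$\int_1^\infty\!\!\int_{|x|\le c_0t}\mathfrak e\,\frac{dx\,dt}t<\infty\qquad\text{and}\qquad\lim_{t\to\infty}\int_{|x|\le c_0t}\mathfrak e\,dx=0 .$$

*Proof.* Fix $c_1\in(c_0,c_s)$ and $0\le\chi\in C_c^\infty(-c_1,c_1)$ with $\chi=1$ on $[-c_0,c_0]$. In this proof $y=x/t$.

As $c\uparrow c_s$ we have $q\to c_s$ and $\ell\to0$, while $A_0$ and $B_0$ tend to the positive numbers $(c_s\pm1)/2$. So we may fix $c=c_*>c_1$ such that, for all $|y|\le c_1$,
$$\operatorname{Re}\frac{q-y}{\bar A_0}\ge|\ell|,\qquad \operatorname{Re}\frac{(q-y)A_0}{\bar A_0}\ge0,\qquad \operatorname{Re}\big((q-y)A_0B_0\big)\ge0.\tag{5.6}$$

*The upper edge.* Let $\varphi'(y)=\chi(y)/(c-y)$. Test (4.5) against $\varphi(x/t)\chi(x/L)$ on $[1,t_1]$ and let $L\to\infty$. The boundary terms are bounded by Lemma 4.2 and Proposition 4.3, and $Z'\equiv0$. So, uniformly in $t_1$,
$$\int_1^{t_1}\!\!\int\varphi'(y)\big[(q-y)\mathfrak m+\mathfrak p+2\ell Z^2\big]\frac{dx\,dt}t=O(1).$$
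Take real parts and apply Proposition 5.1. Terms that are $\equiv0$ contribute $O(1)$. By (5.6), the terms with $d_1,d_2$ are nonnegative and the term with $|X|^2$ absorbs $2\ell Z^2$. Hence
$$\int_1^{t_1}\!\!\int\chi(y)\Big[2(j-\vartheta_c')+\frac{\mathfrak p}{2c_s}\Big]\frac{dx\,dt}t\le C.\tag{5.7}$$

*The lower edge.* By the symmetry of Section 2, the quantities $\mathfrak m,Z,Y$ for $(v,-c)$ equal $-\bar{\mathfrak m},\bar Z,\bar Y$ for $(\bar v,c)$. Apply Proposition 5.1 to the admissible solution $\bar v(-t,x)$. It shows that (5.1) holds at the parameter $-c$, with its last three coefficients replaced by minus their conjugates. In the flux, $q$ is replaced by $-\bar q$. The same argument with $\varphi'=\chi/(c+y)$ gives
$$\int_1^{t_1}\!\!\int\chi(y)\Big[-2(j-\vartheta_{-c}')+\frac{\mathfrak p}{2c_s}\Big]\frac{dx\,dt}t\le C.\tag{5.8}$$

*No winding.* At fixed $t$, the function $Y$ is continuous and nonzero on $[-c_*,c_*]\times\mathbb R$. Choose its argument continuous in both variables, and put $\varpi=\vartheta_{c_*}-\vartheta_{-c_*}$. Proposition 4.3 applies on the whole interval $\mathcal C=[-c_*,c_*]$.

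Where $\epsilon(x)$ is below a small constant, the entire curve $c\mapsto Y_c(x)$ lies within $C\epsilon(x)$ of $v(x)$, and $|v(x)|$ is close to $1$. So $|\varpi|\lesssim\epsilon$ there. The remaining set has bounded measure and $\varpi'$ is bounded, so $\varpi$ is bounded. Thus $|\varpi|\lesssim\epsilon$ everywhere, and $\varpi'\equiv0$.

Adding (5.7) and (5.8) now gives $\int_1^\infty\!\int\chi(y)\,\mathfrak p\,dx\,dt/t<\infty$. By (4.4), the function $E_\chi(t)=\int\chi(x/t)\mathfrak h\,dx$ satisfies $\int_1^\infty E_\chi\,dt/t<\infty$ and $|dE_\chi/dt|\lesssim1/t$. It is therefore integrable and Lipschitz in $\log t$, so it tends to zero. ∎

## 6. Removing a soliton

**Proposition 6.1.** *Let $v$ be admissible and $c\in\sigma(v)$. There are an admissible $\tilde v$ with $\sigma(\tilde v)\subset\sigma(v)\setminus\{c\}$ and a real $C^1$ function $\Xi(t,x)$ such that*
$$|v-\tilde v\,S_c(\Xi)|+|\Xi_x-1|+|\Xi_{xx}|+|\Xi_t+c|\lesssim\tilde\epsilon,\tag{6.1}$$
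*where $\tilde\epsilon$ is the envelope of $\tilde v$.*

*Proof.* **Step 1: the transformation.** For any Weyl solution put $\Omega(z)=\int_{-\infty}^z\Psi\Psi^*$. Then $\Omega$ is real on $\mathbb R$ and $2\operatorname{Im}\Omega_+=N>0$. By Phragmén–Lindelöf, $\operatorname{Im}\Omega>0$ for $0<\operatorname{Im}z\le\delta$.

Let $\tau=1$, or let $\tau=-1$ and $\|w\|_2=1$. In both cases $\omega=1+\tau\Omega$ has no zero in the closed strip. With $\gamma=\arg\omega_+\in(-\pi,\pi)$, define
$$\tilde\Psi=\Psi/\omega,\qquad \tilde F=F/|\omega_+|,\qquad \tilde v=\bar Ae^{-i\gamma}-\bar Be^{i\gamma}.\tag{6.2}$$
Then $\tilde A=Ae^{i\gamma}$ and $\tilde B=Be^{-i\gamma}$. Since $\omega_+'=\tau NB\bar A$ and $\tau N=2|\omega_+|\sin\gamma$,
$$\frac{\omega_+'}{\omega_+}=2B\bar Ae^{-i\gamma}\sin\gamma,\qquad \tilde B\bar{\tilde A}=B\bar A-i\frac{\omega_+'}{\omega_+}.\tag{6.3}$$
So (5.2), and hence (4.1), holds for the transformed quantities. Also $\tilde n=n-2\gamma'$.

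For the given eigenvalue we normalize $\|w\|_2=1$, as Lemma 4.1 permits, and take $\tau=-1$. At fixed $t$, $\omega\to1$ as $x\to-\infty$. By Lemma 3.2(c) and (d),
$$\omega(x+iy)=\frac{|w(x)|^2}{2\kappa}\big(e^{-2i\kappa y}+o(1)\big)\quad\text{as }x\to+\infty.\tag{6.4}$$

**Step 2: uniform bounds.** Define a step function $Z_0$ with values $0$ and $-2\kappa$ as follows. It starts at $0$ and switches whenever $Z$ comes within $\kappa/2$ of the other value. Then $|Z-Z_0|\lesssim|Z(Z+2\kappa)|$. Since $Z$ is Lipschitz, each switch uses a fixed amount of $\int|Z(Z+2\kappa)|^2$. So the number of switches is bounded uniformly in $t$.

By Lemma 3.2(a) and (c), $B\bar A$ equals a function of $Z_0$ up to an error bounded in $L^2$. Multiply the equation
$$\gamma'=\operatorname{Im}(2B\bar Ae^{-i\gamma})\sin\gamma$$
by $\gamma'$ and integrate over a bounded interval. Where $Z_0$ is constant, the main term is the derivative of a bounded function of $\gamma$. Hence $\|\gamma'\|_2^2\lesssim1+\|\gamma'\|_2$ on every bounded interval, and $\|\gamma'\|_2\lesssim1$. Differentiating the equation gives $\|\gamma''\|_2\lesssim1$. With Lemma 3.2(a), this proves $\sup_t\|\tilde v(t)\|_{\mathcal Z}<\infty$.

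**Step 3: the equation.** We have $\Omega_t=-i(\Psi'\Psi^*-\Psi\Psi^{*\prime})$. Differentiating $\Psi/\omega$ gives
$$\tilde\Psi_t=-i(\tilde\Psi''-\tilde U\tilde\Psi),\qquad \tilde U=U-2(\omega'/\omega)' .$$
By (6.4), $\operatorname{Im}(\omega'/\omega)$ is a bounded harmonic function. It vanishes on $\mathbb R$ and equals $\gamma'$ on $y=\delta$. The Cauchy–Riemann equations give $(\log|\omega_+|)''=K\gamma'$. Therefore $\tilde U_\pm=K\tilde\eta\pm i\tilde\eta'$.

Next, (4.1) gives
$$\bar F\dot F=\operatorname{Re}(\bar a'b-\bar ab')+i\Big[\operatorname{Im}(\bar bb'-\bar aa')-\tfrac n2(|a|^2+|b|^2)+\tfrac14N\Big].$$
We check that the equation $F_t=\dot F$ is preserved.

- For the imaginary part, divide by $N$. The transformation changes the first term in the bracket by $-\gamma'(|A|^2+|B|^2)$ and the second by the opposite amount. It leaves $\arg F$ unchanged.
- For the real part, use $\frac12\tilde N=\operatorname{Im}(\Omega_+/\omega_+)$ and
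$$\partial_t(\Omega_+/\omega_+)=i(\bar a'b-\bar ab')/\omega_+^2=i(\bar{\tilde a}'\tilde b-\bar{\tilde a}\tilde b').$$

So both evolution equations of Lemma 4.1 hold for the transformed quantities. Differentiate $\tilde a-\tilde b=\bar{\tilde v}\tilde F$ in $t$ and use the first identity in (4.2). Since $\tilde F\ne0$, the function $\tilde v$ solves (1.1), and it is admissible.

**Step 4: the inverse transformation.** By (6.4), $(\tilde F,\tilde\Psi)$ gives the Weyl solution of $\tilde v$, with $|\tilde w|=e^{\kappa x+o(|x|)}$. So $c\notin\sigma(\tilde v)$, and Proposition 4.3 applies to $\tilde v$ at $c$. Also $\tilde\Omega=\Omega/\omega$, so $1+\tilde\Omega=1/\omega$. Hence $v$ is the transform of $\tilde v$ with $\tau=1$.

Define $\Xi$ by $e^{2\kappa\Xi}=|\tilde w|^2/2\kappa$. The bounds on its derivatives in (6.1) follow from (4.3), Lemma 3.2(b) and Proposition 4.3. Furthermore,
$$\tilde\Omega'(x+iy)=|\tilde w|^2\big(e^{2i\kappa y}+O(\tilde\epsilon)\big),\qquad (e^{2\kappa\Xi})'=|\tilde w|^2\big(1+O(\tilde\epsilon)\big),$$
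and $|\tilde w(x_1)|^2\lesssim e^{-\kappa(x-x_1)}|\tilde w(x)|^2$ for $x_1<x$. Integrating from $-\infty$ gives
$$\tilde\Omega(x+iy)=e^{2\kappa\Xi}\big(e^{2i\kappa y}+O(\tilde\epsilon)\big).\tag{6.5}$$
Since $0<2\delta\kappa<\pi$, this implies $\arg(1+\tilde\Omega_+)=\Gamma(\Xi)+O(\tilde\epsilon)$. Now use (6.2), Proposition 4.3 and $S_c=\bar A_0e^{-i\Gamma}-\bar B_0e^{i\Gamma}$. This proves (6.1).

**Step 5: the other eigenvalues.** Return to the general transformation of Step 1. Let $(F_1,\Psi_1)$ be the Weyl solution at another parameter, with associated $a_1,b_1$. Given $a_1-b_1=\bar vF_1$, the second equation in (4.1) is equivalent to
$$(F_1\bar F)'=i(a_1\bar b-b_1\bar a).\tag{6.6}$$
Put $I_-=\int_{-\infty}^xa_1\bar b$ and $I_+=\int_{-\infty}^xb_1\bar a$, so that $F_1\bar F=i(I_--I_+)$. Define
$$\tilde\Psi_1=\Psi_1-\frac{\tau\Psi}\omega\int_{-\infty}^z\Psi_1\Psi^*,\qquad \tilde F_1=\frac{i(I_-e^{i\gamma}-I_+e^{-i\gamma})}{\bar F}.$$
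Then $\tilde a_1=a_1-\tau aI_-/\omega_-$ and $\tilde b_1=b_1-\tau bI_+/\omega_+$. Using $\tau N=-i(\omega_+-\omega_-)$, we find
$$\tilde a_1-\tilde b_1=(Ae^{i\gamma}-Be^{-i\gamma})\tilde F_1 .$$
Equation (6.6) holds for the transformed quantities, because
$$\tilde F_1\bar{\tilde F}=i\Big(\frac{I_-}{\omega_-}-\frac{I_+}{\omega_+}\Big),\qquad\Big(\frac{I_-}{\omega_-}\Big)'=\tilde a_1\bar{\tilde b},\qquad\Big(\frac{I_+}{\omega_+}\Big)'=\tilde b_1\bar{\tilde a}.$$
So we have a solution of the transformed Lax problem.

Apply this to the transformation with $\tau=1$ that takes $\tilde v$ to $v$, and to an eigenfunction of $\tilde v$ with decay rate $\kappa_1$. By (6.5), the resulting solution is $O(e^{-\min(\kappa,\kappa_1)x+o(x)})$ at $+\infty$. At $-\infty$ it decays exponentially, and its holomorphic component is asymptotic to $\Psi_1$ on $\mathbb R$, so it is nonzero. Hence $\sigma(\tilde v)\subset\sigma(v)$. ∎

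## 7. Proofs of Theorem 1 and Corollary 2

Call an admissible $v$ *quiet at* $c'\in(-c_s,c_s)$ if, for some $d>0$, the integral of $\mathfrak e$ over the window $J_t=\{|x-c't|\le d\,t\}$ tends to zero as $t\to+\infty$.

**Lemma 7.1.** *Let $v,\tilde v,c$ be as in Proposition 6.1, and let $\tilde v$ be quiet at $c'$.*

*(i) If $c'\ne c$, then $v$ is quiet at $c'$.*

*(ii) If $c'=c$, there are $\theta(t)$ and $x(t)=ct+O(\sqrt t)$, with $\dot x\to c$, such that $e^{-i\theta}v(t,x(t)+\cdot)\to S_c$ in $H^1_{\rm loc}$. For small $d$,*
$$\|v'-e^{i\theta}S_c'(\cdot-x(t))\|_{L^2(J_t)}+\||v|^2-|S_c(\cdot-x(t))|^2\|_{L^2(J_t)}\to0 .$$

*Proof.* By (6.1), the function $\Xi(t,x+ct)-x$ has both first derivatives bounded in $L^2_x$. Its average over $x\in[0,L]$ therefore changes by $O(tL^{-1/2})$ in time $t$. Its oscillation on $[-L,L]$ is $O(L^{1/2})$. Taking $L=2c_st$ gives
$$\Xi=x-ct+O(\sqrt t)\qquad\text{for }|x|\le c_st,\ t\ge1.\tag{7.1}$$

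After decreasing $d$, we have $\tilde\epsilon\to0$ in $L^2(J_t)\cap L^\infty(J_t)$. So $\Xi_x\to1$ and $\Xi_t\to-c$ uniformly on $J_t$. Also $v-\tilde vS_c(\Xi)\to0$ in $L^2(J_t)$, and its second derivative is bounded in $L^2(J_t)$. By interpolation it tends to zero in $H^1(J_t)$. Consequently
$$\|v'-\tilde vS_c'(\Xi)\|_{L^2(J_t)}+\||v|^2-|S_c(\Xi)|^2\|_{L^2(J_t)}\to0.\tag{7.2}$$

If $c'\ne c$, take $d<|c-c'|$. By (7.1), $|\Xi|\to\infty$ uniformly on $J_t$, and (i) follows.

If $c'=c$, then for large $t$ the function $\Xi(t,\cdot)$ has a unique zero $x(t)$ in $J_t$. It satisfies $x(t)=ct+O(\sqrt t)$ and $\dot x=-\Xi_t/\Xi_x\to c$. Let $\theta(t)=\arg\tilde v(t,x(t))$. Then $e^{-i\theta}\tilde v(t,x(t)+x)\to1$ and $\Xi(t,x(t)+x)\to x$ locally uniformly. Since $S_c'$ and $|S_c|^2-1$ decay exponentially, (ii) follows from (7.2) by dominated convergence. ∎

**Proof of Theorem 1.** Discreteness of $\sigma$ is Lemma 3.3. We claim that *every admissible $v$ is quiet at every $c'\notin\sigma(v)$.*

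Fix $c_0\in(|c'|,c_s)$ and take $c_*$ from Theorem 5.2. This number does not depend on $v$, so we can induct on the finite cardinality of $\sigma(v)\cap[-c_*,c_*]$. If it is zero, Theorem 5.2 applies. Otherwise remove one such eigenvalue by Proposition 6.1. The new solution is quiet at $c'$ by induction, and so is $v$ by Lemma 7.1(i).

Now let $c\in\sigma(v)$ and remove it. By the claim, $\tilde v$ is quiet at $c$, so Lemma 7.1(ii) applies. Cover $[-c_0,c_0]$ by finitely many of the resulting velocity windows, each containing no eigenvalue except possibly its centre. This proves (a) and (b) for $v$, with profiles $S_c$, speeds $c$, and the cone $|x|\le c_0t$.

It remains to return to $u$. Since $\Theta_x=\frac12(|u|^2-1)$, near each centre $\Theta$ converges in $C^1_{\rm loc}$ to $-\Gamma$, up to a function of $t$. This gives (a). Given (a), statement (b) is equivalent to the following: the integral of $|u_x|^2+(|u|^2-1)^2$ over the part of $I_t$ at distance more than $L$ from the centres vanishes as $t\to\infty$ and then $L\to\infty$. That density is comparable to $\mathfrak e$, so (b) follows. For negative times, apply the result to $\bar v(-t,x)$. ∎

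**Proof of Corollary 2.** Fix a finite subset of $\sigma$. By Theorem 1(a) and weak lower semicontinuity, the $L$-neighbourhoods of the corresponding centres asymptotically carry energy at least $\sum E(Q_c)-o_{L\to\infty}(1)$. Since $\mathfrak h\ge\mathfrak e/6$, this proves (i). It also bounds the square of the $\limsup$ in (ii) by $C(E(u_0)-\sum E(Q_c))$. Here $C$ depends on $\sup_t\|u\|_\infty$, which is controlled by $E$. As $E$ is continuous, it remains to show that eigenvalues persist.

Consider the self-adjoint operator
$$\mathcal M_\lambda=\begin{pmatrix}D-\lambda&v\\ \bar v&-2\tanh\delta D\end{pmatrix}$$
with domain $H^1\oplus L^2$. Its kernel consists of the pairs $(f,g/2)$ coming from square integrable solutions of (1.3). For these, (3.1) holds by the Fourier transform, and the proof of Lemma 3.2 shows that they decay exponentially. So the kernel has dimension one if $c\in\sigma(v)$, and is trivial otherwise.

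Conjugate the first component by $e^{i\theta}$ as in Lemma 3.1. As a map $H^{1/2}\oplus L^2\to H^{-1/2}\oplus L^2$, the operator becomes a compact perturbation of the invertible operator with $v=1$. So for $c\in\sigma(v)$, zero is an isolated simple eigenvalue. Its derivative in $\lambda$ is $-\|f\|_2^2<0$, for a normalized eigenvector.

After conjugation by $e^{i\Theta}$ instead, $\mathcal M_\lambda$ depends norm-continuously on $u_0\in L^\infty$. The sign change of the eigenvalue therefore persists, and the intermediate value theorem completes the proof. ∎

## 8. Proof of Theorem 3

Solutions of the Gross–Pitaevskii equation with data in $\mathcal Z$ are global and satisfy $\sup_t\|v(t)\|_{\mathcal Z}<\infty$; see [14]. The argument above applies with the strip replaced by the real line. We list the formulas that change.

**Constants.** Take $\lambda=c$, $\Lambda(\xi)=\xi+1/\xi$, $\zeta=\frac c2-i\kappa$, $q=2\bar\zeta$, and $\ell=1-q^2/4=-i\kappa q$. The Lax problem is
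$$Dw=\bar vf,\qquad Df+vw=\lambda f.\tag{8.1}$$

**Section 3.** The Fredholm arguments apply to $\mathcal L=D+vD^{-1}\bar v$. Since $(|f|^2-|w|^2)'=0$, a Weyl solution has $|f|=|w|$. It never vanishes, by uniqueness for ordinary differential equations. With $Y=f/(\zeta w)$, direct computation gives
$$Z=i\zeta(\bar vY-1),\qquad\vartheta'=-2s,\qquad\eta=|Z|^2+cs+2\kappa r,\qquad R=\eta+i\zeta\bar v'Y.\tag{8.2}$$
In particular $|Y|=1$ and $|Y-v|=|Z|$. The bound $|R|\lesssim\epsilon$ becomes $|R|\le|\eta|+|v'|$. This suffices for (3.5), Lemma 3.3 and the bound $|Z|\lesssim\epsilon$ of Proposition 4.3.

**Section 4.** Take $U=2\eta$ and $\dot F=v'\Psi-v\Psi'$. Lemma 4.1, (4.3) and (4.5) hold with $\mathfrak p=4|v'|^2+2\eta^2$ and $\mathfrak h=\mathfrak e$. Lemma 4.2 follows from
$$R=q^{-1}(2j+q\eta+i\eta')+O(|v'||Z|).$$

**Section 5.** By (8.2), Proposition 5.1 becomes the pointwise identity
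$$\mathfrak m=2(j-\vartheta')+q|Z|^2 .$$
Replace (5.6) by $\operatorname{Re}((q-y)q)\ge2|\ell|$. The proof of Theorem 5.2 is otherwise unchanged.

**Section 6.** Put $\omega=1+\tau\int_{-\infty}^x|w|^2$ and $k=\omega'/\omega$. The transformation is
$$(\tilde F,\tilde\Psi)=(F,\Psi)/\omega,\qquad \tilde v=v-ik\,f/w .$$
It preserves (8.1), and
$$k'=2(\kappa+r)k-k^2,\qquad \tilde n=n-k'.$$
Thus $\tilde U=2\tilde\eta$. The quotient $\dot F/F$ changes by $k(c-2s)=-\omega_t/\omega$. So both evolution equations are preserved, which gives Step 3.

For $\tau=-1$, the function $k=-|w|^2/\int_x^\infty|w|^2$ is bounded because $Z$ is. Step 2, applied to the equation for $k$, bounds $k'$ in $H^1$. Since $\vartheta'=-2s$ is bounded in $H^1$, the solution $\tilde v$ is admissible. In Step 5 use
$$(\tilde F_1,\tilde\Psi_1)=(F_1,\Psi_1)-\frac\tau\omega(F,\Psi)\int_{-\infty}^x\Psi_1\bar\Psi .$$
Step 4 gives (6.1) with
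$$S_c=1-i\zeta\kappa(1+\tanh\kappa x)=-i\zeta\,(\kappa\tanh\kappa x+ic/2),$$
except that the bounds for $\Xi_{xx}$ and $\Xi_t+c$ contain the extra term $|\tilde v'|$.

**Section 7.** The extra term is bounded in $L^2\cap L^\infty$. By interpolation with the bound on $\tilde v''$, it tends to zero uniformly on quiet windows. So Lemma 7.1 and the induction apply, and Theorem 3 follows. ∎
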